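\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand*{\Z}{\mathbf{Z}}
\newcommand*{\Q}{\mathbf{Q}}
\newcommand*{\R}{\mathbf{R}}
\newcommand*{\F}{\mathbf{F}}
\renewcommand*{\P}{\mathbf{P}}
\newcommand*{\calO}{\mathcal{O}}
\newcommand*{\calL}{\mathcal{L}}
\newcommand*{\calH}{\mathcal{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{RATIONAL CONNECTEDNESS WITHOUT UNIRATIONALITY IN POSITIVE CHARACTERISTIC}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every algebraically closed field of positive characteristic, we construct smooth projective rationally connected varieties that are not unirational. They are complete intersections, and the obstruction is a rigidity theorem which bounds the linear span of every rational curve on them. We also answer a question of Koll\'ar by showing that a smooth projective geometrically unirational surface with a rational point need not be unirational, and we construct a smooth projective threefold that is rationally chain connected but not rationally connected.
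\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theory of rationally connected varieties rests on the following theorem of Koll\'ar, Miyaoka, and Mori.

\begin{theorem}[{\cite{kmm}, \cite[IV.3.9, IV.3.10]{kollarbook}}]
\label{kmmthm}
Let $X$ be a smooth projective variety over an uncountable algebraically closed field of characteristic $0$. The following are equivalent:
\begin{itemize}
\item[(i)] Two general points of $X$ are joined by a chain of rational curves.
\item[(ii)] Two general points of $X$ lie on a rational curve.
\item[(iii)] Every finite set of points of $X$ lies on a rational curve.
\end{itemize}
\end{theorem}

In any characteristic, a variety satisfying (i) is called {\em rationally chain connected}, and one satisfying (ii) is called {\em rationally connected}. Unirational varieties are rationally connected, and whether the converse holds is one of the oldest questions in the subject; see \cite[\S7]{araujokollar}. It is generally expected to fail, but to our knowledge no counterexample has been given over an algebraically closed field of any characteristic. The difficulty is that one has to exclude parametrizations of all degrees on a variety which does carry many rational curves. Our main result settles the question in positive characteristic.

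\begin{theorem}
\label{main}
Over every algebraically closed field of characteristic $p > 0$, there is a smooth projective rationally connected variety which is not unirational.
\end{theorem}

To describe the examples we need some notation. Let $k$ be algebraically closed of characteristic $p$, let $q > 1$ be a power of $p$, and write $v^{(q)}$ for the coordinatewise $q$th power of a vector $v$. To a bilinear map $A\colon k^N \times k^N \rightarrow k^m$ we attach the scheme
\[
X_{A,q} := \{[v] \mid A(v, v^{(q)}) = 0\} \subset \P^{N-1},
\]
an intersection of $m$ hypersurfaces of degree $q+1$. Such hypersurfaces behave in many ways like quadrics. Shioda \cite{shioda} found that the Fermat surface of degree $q+1$ is unirational. Shimada \cite{shimada} proved unirationality for general intersections of $m$ of them once $N$ is at least of the order of $m^2$, and Cheng \cite{cheng} has recently extended this to a much wider class of equations. We work in the range where $N$ is a fixed multiple of $m$, and there we find the opposite behavior.

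\begin{theorem}[Rigidity Theorem]
\label{rigidity}
For each integer $c \geq 2$ there are integers $B$ and $m_0$, depending only on $c$, with the following property. Let $m \geq m_0$ and $N = cm$, and let $q$ be a power of $p$ which is sufficiently large in terms of $p$, $c$, and $m$. Then for general $A$, every unirational subvariety of $X_{A,q}$, and in particular every rational curve, lies in a linear subspace of $\P^{N-1}$ of dimension $< B$.
\end{theorem}

No restriction is placed on the degree of the curve or on the separability of the parametrization. On the other hand, these varieties do contain a large supply of rational curves.

\begin{theorem}
\label{rpoints}
Let $r \geq 2$, $c \geq 4r^2 - 1$, $m \geq 1$, and $N = cm$. For every $q$ and general $A$, the scheme $X_{A,q}$ is a smooth connected complete intersection, and any $r$ of its points, over any algebraically closed extension of $k$, lie on a rational curve in $X_{A,q}$.
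\end{theorem}

\begin{proof}[Proof of Theorem $\ref{main}$]
Take $c = 15$ and $m \geq \max\{m_0, B\}$, and then take $q$ large and $A$ general. Theorem \ref{rpoints} with $r = 2$ shows that $X_{A,q}$ is smooth and rationally connected. Its dimension is $14m - 1 \geq B$, so it is not unirational by Theorem \ref{rigidity}.
\end{proof}

The same argument gives, for every $r$, a non-unirational variety on which any $r$ points lie on a rational curve. Since $B+1$ linearly independent points do not lie on one, the implication (ii)$\implies$(iii) of Theorem \ref{kmmthm} also fails in characteristic $p$.

This work began with a theorem of Rosengarten \cite[Th.\,1.6]{rosengarten}: an algebraic group over a field $K$ which becomes unirational over a separable extension is unirational over $K$. His proof also rests on a rigidity theorem for rational curves, although our methods are different. The corresponding problem for varieties was raised by Koll\'ar \cite[Question 4]{kollarcubic}. For a smooth projective geometrically unirational variety $X$ over an infinite field $K$, he considers three properties: that $X$ is unirational over $K$, that $X(K)$ is dense, and that $X(K) \neq \emptyset$. He expects them to be inequivalent, and notes that no counterexample is known. Over imperfect fields there are examples that are regular but not smooth, due to Koll\'ar \cite{kollarcubic} and to Oguiso and Schr\"oer \cite{oguisoschroer}. Equations of the kind used above give smooth ones.

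\begin{theorem}
\label{descent}
Let $L/K$ be a separable quadratic extension of fields of characteristic $p > 0$. There is a smooth projective geometrically connected $K$-surface $Z'$ such that $Z'(K) \neq \emptyset$ and $Z'_L$ is unirational over $L$, but $Z'(K(t_1, \dots, t_n)) = Z'(K)$ for all $n$. In particular, $Z'$ is not unirational over $K$. When $p = 2$, one may take $Z'$ to be a K3 surface.
\end{theorem}

Apply this to $\F_{p^2}/\F_p$. Then $Z'(\F_p(t))$ is finite and nonempty. Over $\F_p(\!(t)\!)$ the rational points are dense, by the implicit function theorem, and yet the surface is not unirational, by the theorem applied to $\F_{p^2}(\!(t)\!)/\F_p(\!(t)\!)$. Thus no two of Koll\'ar's three properties are equivalent, and Rosengarten's theorem does not extend from groups to pointed varieties.

Taking $K$ to be the function field of $\P^1$, we also obtain the failure of the remaining implication in Theorem \ref{kmmthm}.

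\begin{theorem}
\label{chains}
Over every algebraically closed field of characteristic $p > 0$, there is a smooth projective threefold which is rationally chain connected but not rationally connected.
\end{theorem}

We do not know of an earlier smooth example. The closest one that we know is a threefold of Gounelas \cite[\S8]{gounelas}, whose maximal rationally connected quotient is rationally connected but which is not itself chain connected.

Let us be clear about the limits of these results. The varieties in Theorem \ref{main} are of general type, so they are not separably rationally connected. We prove nothing about Fano varieties or about characteristic $0$. (The preprint \cite{maguire} asserts that the two notions in our title agree in characteristic $0$. We have not checked that claim and make no use of it.) The dimensions of our examples are very large, and the proof gives no explicit value of $q$.

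Here is the idea behind Theorem \ref{rigidity}. A curve $\sum_{s \in \Sigma} v_st^s$ depends on $N|\Sigma|$ parameters, and lying on $X_{A,q}$ imposes $m|\Sigma + q\Sigma|$ conditions on them. As in the problem of sums of dilates studied by Konyagin and {\L}aba \cite{konyaginlaba}, the ratio $|\Sigma + q\Sigma|/|\Sigma|$ is large when $|\Sigma|$ and $q$ are, which suggests that $|\Sigma|$ is bounded. Such a count is only a heuristic unless the configuration has bounded size. We extract bounded configurations from an arbitrary curve by filtering its function field in two ways, by order of inseparability and by height. The two filtrations play the roles of the lowest and highest base $q$ digits of the exponents. If the curve has large span, then an inequality of Ruzsa forces a large jump in each filtration, and a general $A$ cannot accommodate both jumps.

The plan of the paper is as follows. In \S\ref{genericsection} we isolate the genericity condition on $A$. The two main estimates are proved in \S\ref{spansection} for abstract fields. In \S\ref{filtsection} we construct the filtrations and prove Theorem \ref{rigidity}. Theorem \ref{rpoints} is proved in \S\ref{connsection}, and Theorems \ref{descent} and \ref{chains} in \S\ref{twistsection}. Each of the last two sections can be read independently of the rest.

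\subsection{Notation and Conventions}

A variety is an integral separated scheme of finite type over a field. It is {\em unirational} if it receives a dominant rational map, not necessarily separable, from a projective space. A {\em rational curve} is the image of a nonconstant morphism from $\P^1$. Over a countable field, conditions (i) and (ii) of Theorem \ref{kmmthm} are to be tested after passing to an uncountable algebraically closed extension. ``General'' means ``in a dense Zariski open set.''

We use the standard facts on linear disjointness in \cite[Ch.\,VIII, \S\S3--4]{lang}. In particular, two extensions of an algebraically closed field are linearly disjoint over it if and only if they are algebraically independent over it.

Throughout \S\S\ref{genericsection}--\ref{filtsection} we fix $c \geq 2$ and put
\begin{equation}
\label{constants}
\delta := 2c^2 + c + 1, \qquad B := (2c)^{\delta - 1}, \qquad D := 3c^2B^3, \qquad m_0 := (2cD+1)D^2 + 1.
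\end{equation}
We also fix $m \geq m_0$ and $N := cm$.

\section{Generic bilinear maps}
\label{genericsection}

The proof of the rigidity theorem uses a single property of $A$, and this property does not involve $q$. We regard $A$ as a linear map on the tensor product.

\begin{definition}
\label{expdef}
A bilinear map $A\colon k^N \times k^N \rightarrow k^m$ is {\em expanding} if, for every field extension $F/k$ and all subspaces $P, Q \subset F^N$ of dimension $\leq D$, one has
\[
\dim \ker(A|P \otimes Q) \leq c(\dim P + \dim Q).
\]
\end{definition}

This condition is preserved by transposing $A$.

\begin{lemma}
\label{expopen}
There is a dense open $\F_p$-subscheme of the affine space of bilinear maps whose points over any field of characteristic $p$ are expanding.
\end{lemma}

\begin{proof}
Fix $1 \leq a, b \leq D$ and let $\rho := c(a+b) + 1 \leq 2cD + 1$. Consider triples $(P, Q, R)$, where $P$ and $Q$ are subspaces of dimensions $a$ and $b$ and $R \subset P \otimes Q$ has dimension $\rho$. They form a projective $\F_p$-scheme of dimension at most $N(a+b) + \rho ab$. For a given triple, the equation $A(R) = 0$ imposes $m\rho = N(a+b) + m$ independent linear conditions on $A$. Since $m > \rho ab$, the maps $A$ which kill some such $R$ form a proper closed subset. Remove these subsets for all $a$ and $b$.
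\end{proof}

\section{Spans over subfields}
\label{spansection}

In this section $\Omega$ is an algebraically closed field, and $A$ is an expanding map defined over a subfield $k$. All subfields of $\Omega$ that we mention contain $k$. We fix nonzero vectors $x, y \in \Omega^N$ with
\[
A(x, y) = 0.
\]
For a subfield $F \subset \Omega$ and a vector $z$ over $\Omega$, let $d_F(z)$ denote the dimension of the $F$-span of the coordinates of $z$. Equivalently, $d_F(z)$ is the dimension of the smallest subspace defined over $F$ that contains $z$. It can only decrease when $F$ is enlarged. Let $P$, $Q$, and $R$ be these smallest subspaces for $x$, $y$, and $x \otimes y$. Then $R \subset \ker(A|P \otimes Q)$, so
\begin{equation}
\label{basic}
d_F(x \otimes y) \leq c\,(d_F(x) + d_F(y)) \qquad \mbox{whenever } d_F(x), d_F(y) \leq D.
\end{equation}

\begin{definition}
An algebraically closed subfield $F \subset \Omega$ is a {\em jump for $(x,y)$} if
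\[
d_F(y) \leq B \qquad \mbox{and} \qquad d_F(x) > 2c\,d_F(y).
\]
\end{definition}

We will prove one result which produces jumps and another which restricts them. The first depends on the following theorem.

\begin{theorem}[{Ruzsa \cite[Cor.\,1.1]{ruzsa}}]
\label{ruzsathm}
Let $\Sigma, \Sigma' \subset \R^n$ be finite nonempty sets with $|\Sigma| \geq |\Sigma'|$, such that $\Sigma + \Sigma'$ lies in no affine hyperplane. Then $|\Sigma + \Sigma'| \geq |\Sigma| + n|\Sigma'| - n(n+1)/2$.
\end{theorem}

We transfer it to fields by means of a valuation. This is a standard device; compare \cite{bcz}.

\begin{lemma}
\label{ruzsafields}
Let $F \subset \Omega$ be algebraically closed, and suppose that $d_F(x) \geq d_F(y)$. If the ratios of the nonzero coordinates of $x$ generate a field of transcendence degree $\geq \delta$ over $F$, then
\[
d_F(x \otimes y) \geq d_F(x) + \delta\, d_F(y) - \delta(\delta+1)/2.
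\]
\end{lemma}

\begin{proof}
Let $M$ be the field generated over $F$ by the coordinates of $x$ and $y$. Choose a transcendence basis $\xi_1, \dots, \xi_n$ of $M/F$ such that $\xi_1, \dots, \xi_\delta$ are ratios of coordinates of $x$, all with the same denominator. Extend the lexicographic monomial valuation of $F(\xi_1, \dots, \xi_n)$ to a valuation $v\colon M^\times \rightarrow \Q^n$. Its residue field is algebraic over $F$, hence equal to $F$. It follows that $v$ takes exactly $e$ values on the nonzero elements of any $e$-dimensional $F$-subspace of $M$.

Let $\Sigma$ and $\Sigma'$ be the sets of values on the $F$-spans of the coordinates of $x$ and of $y$. Then $|\Sigma| = d_F(x)$, $|\Sigma'| = d_F(y)$, and $|\Sigma + \Sigma'| \leq d_F(x \otimes y)$. The independent vectors $v(\xi_1), \dots, v(\xi_\delta)$ are differences of elements of $\Sigma$. A general linear map $\R^n \rightarrow \R^\delta$ is therefore injective on $\Sigma + \Sigma'$ and carries it into no affine hyperplane. Now apply Theorem \ref{ruzsathm} to the images of $\Sigma$ and $\Sigma'$.
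\end{proof}

\begin{proposition}
\label{jumpsexist}
Let $\mathcal{C}$ be a set of algebraically closed subfields of $\Omega$ which is totally ordered by inclusion. Suppose that for every integer $1 \leq j \leq B$ there is $F \in \mathcal{C}$ with $d_F(y) \leq j < d_F(x)$. Then $\mathcal{C}$ contains a jump for $(x,y)$.
\end{proposition}

\begin{proof}
Suppose not. Applying the hypothesis with $j = (2c)^i$ for $0 \leq i \leq \delta - 1$, we obtain $F_i \in \mathcal{C}$ such that
\[
d_{F_i}(y) \leq (2c)^i < d_{F_i}(x) \leq 2c\,d_{F_i}(y) \leq (2c)^{i+1}.
\]
Put $F_{-1} := \Omega$, so that $d_{F_{-1}}(x) = 1$. The numbers $d_{F_i}(x)$ increase strictly with $i$, so $F_{-1} \supset F_0 \supset \dots \supset F_{\delta-1}$.

Let $M_i$ be the field generated over $F_i$ by the ratios of the nonzero coordinates of $x$, and let $\tau_i$ be its transcendence degree over $F_i$. Then $\tau_{i-1} \leq \tau_i$. If equality held, then $M_i$ and $F_{i-1}$ would be algebraically independent over $F_i$, hence linearly disjoint, and we would have $d_{F_{i-1}}(x) = d_{F_i}(x)$. Therefore $\tau_{\delta-1} \geq \delta$.

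Let $F := F_{\delta-1}$. We have $d_F(x) > B \geq d_F(y)$, and $B \geq 4^{\delta-1} \geq \delta(\delta+1)/2$. Lemma \ref{ruzsafields} thus gives $d_F(x \otimes y) \geq \delta\,d_F(y)$. On the other hand, $d_F(x) \leq 2c\,d_F(y) \leq 2cB \leq D$, so (\ref{basic}) gives
\[
d_F(x \otimes y) \leq c(2c+1)\,d_F(y) = (\delta - 1)\,d_F(y).
\]
This is a contradiction.
\end{proof}

The second result says that jumps in opposite directions cannot occur independently. Its proof is geometric, and the next lemma supplies the translation.

\begin{lemma}
\label{model}
Let $F \subset \calL, \calH \subset \Omega$ be algebraically closed subfields, with $\calL$ and $\calH$ linearly disjoint over $F$. There are affine $F$-varieties $S$, $T$, $Y$ and a morphism $Y \rightarrow S \times T$ such that $F[Y]$ is a subring of $\Omega$ containing the coordinates of $x$ and $y$, and such that the following hold when $x$ and $y$ are viewed as maps $Y(F) \rightarrow F^N$.
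\begin{itemize}
\item[(i)] For general $s \in S(F)$, the fiber $Y_s$ is irreducible and dominates $T$. The spans of $x(Y_s)$ and $y(Y_s)$ have dimensions $d_{\calL}(x)$ and $d_{\calL}(y)$.
\item[(ii)] For general $t \in T(F)$, the fiber $Y_t$ is irreducible and dominates $S$. The spans of $x(Y_t)$ and $y(Y_t)$ have dimensions $d_{\calH}(x)$ and $d_{\calH}(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
The ideal of polynomial relations among the coordinates of $x$ and $y$ over the compositum $\calL\calH$ is finitely generated. Choose finite tuples $u$ in $\calL$ and $w$ in $\calH$ such that it has generators with coefficients in $F(u,w)$. Then $F(u,w,x,y)$ is linearly disjoint from $\calL\calH$ over $F(u,w)$. Put
\[
S := \Spec F[u], \qquad T := \Spec F[w], \qquad Y := \Spec F[u,w,x,y].
\]
The map $Y \rightarrow S \times T$ is dominant because $\calL$ and $\calH$ are linearly disjoint over $F$. For the same reason, $F(u,w)$ is linearly disjoint from $\calL$ over $F(u)$. By transitivity, so is $F(u,w,x,y)$. Hence $Y \times_S \Spec \calL = \Spec \calL[w,x,y]$. This geometric generic fiber is integral, and the spans of $x$ and $y$ on it have dimensions $d_{\calL}(x)$ and $d_{\calL}(y)$.

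Geometric irreducibility of fibers is a constructible condition on $S$. So is the condition that $x$ span a space of dimension $\geq a$ on a fiber, since it holds exactly on the image of the open subset $\{x(\eta_1) \wedge \dots \wedge x(\eta_a) \neq 0\}$ of the $a$-fold fiber power of $Y$ over $S$. The same goes for $y$. Finally, the image of $Y$ contains a dense open subset of $S \times T$, so the general $Y_s$ dominates $T$. This proves (i), and (ii) follows by symmetry.
\end{proof}

\begin{proposition}
\label{notwojumps}
Let $F \subset \calL, \calH \subset \Omega$ be algebraically closed subfields, with $\calL$ and $\calH$ linearly disjoint over $F$. If $\calL$ is a jump for $(x,y)$, then $\calH$ is not a jump for $(y,x)$.
\end{proposition}

\begin{proof}
Suppose that both are jumps. Put $\alpha := d_{\calL}(x)$, $\alpha' := d_{\calL}(y)$, and $\beta := d_{\calH}(x)$, so that $\alpha', \beta \leq B$ and $\alpha > 2c\alpha'$. We will show that
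\begin{equation}
\label{twoclaims}
d_F(x \otimes y) > 2c\,d_F(y) \qquad \mbox{and} \qquad d_F(y) \leq D.
\end{equation}
The hypotheses are unchanged if we interchange $(x, \calL)$ with $(y, \calH)$ and transpose $A$. So (\ref{twoclaims}) will also hold with $x$ in place of $y$ on the right of the first inequality and in the second. Together, these four inequalities contradict (\ref{basic}).

Take $Y \rightarrow S \times T$ as in Lemma \ref{model}, and let $S^\circ$ and $T^\circ$ be dense open sets on which (i) and (ii) hold. For every $\eta \in Y(F)$ we have $A(x(\eta), y(\eta)) = 0$. The spans of the maps $x$, $y$, and $x \otimes y$ on all of $Y(F)$ have dimensions $d_F(x)$, $d_F(y)$, and $d_F(x \otimes y)$.

Given $s_1, \dots, s_e \in S^\circ(F)$, let $Q_i$ be the span of $y(Y_{s_1} \cup \dots \cup Y_{s_i})$, with $Q_0 := 0$. Then $\dim Q_i \leq i\alpha'$. Call the sequence {\em strict} if $Q_{i-1} \neq Q_i$ for all $i$. The fibers over $S^\circ$ are dense in $Y$, so a strict sequence that cannot be extended has $\dim Q_e = d_F(y)$. Its length therefore satisfies
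\begin{equation}
\label{length}
e\alpha' \geq d_F(y).
\end{equation}

We claim that for any strict sequence $s_1, \dots, s_e$ and any $1 \leq a \leq \alpha$, there are $t_1, \dots, t_a \in T^\circ(F)$ and points $\eta_{ij} \in Y(F)$ above $(s_i, t_j)$ such that the $ea$ tensors
\[
x(\eta_{ij}) \otimes y(\eta_{ij})
\]
are linearly independent. Let $O_i \subset (Y_{s_i})^a$ be the set of $(\eta_1, \dots, \eta_a)$ such that the $x(\eta_j)$ are linearly independent and no $y(\eta_j)$ lies in $Q_{i-1}$. Each of these conditions is open and nonempty, and $(Y_{s_i})^a$ is irreducible and dominates $T^a$. So the image of $O_i$ contains a dense open subset of $T^a$. Choose $(t_1, \dots, t_a) \in (T^\circ)^a$ in all $e$ of these images, and lift it to $(\eta_{i1}, \dots, \eta_{ia}) \in O_i$ for each $i$. Given a nontrivial linear relation among the tensors, let $i$ be the largest first index that occurs in it. Reducing modulo $F^N \otimes Q_{i-1}$ leaves a relation among tensors whose left factors are independent and whose right factors are nonzero. This is impossible, and the claim follows.

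First apply the claim with $a = \alpha$ to a strict sequence that cannot be extended. By (\ref{length}),
\[
d_F(x \otimes y) \geq e\alpha > 2c\,e\alpha' \geq 2c\,d_F(y),
\]
which is the first half of (\ref{twoclaims}).

Next put $a := c\alpha' + 1 \leq \alpha$, and suppose that there is a strict sequence of length $e := ca\beta + 1$. The tensors provided by the claim lie in $\ker(A|P \otimes Q_e)$, where $P$ is the span of $x(Y_{t_1} \cup \dots \cup Y_{t_a})$. We have $\dim P \leq a\beta \leq D$ and
\[
\dim Q_e \leq e\alpha' \leq (c(cB+1)B + 1)B \leq D.
\]
Because $A$ is expanding, $ea \leq c(a\beta + e\alpha')$. This says that $e \leq ca\beta$, which is false. Hence every strict sequence has length at most $ca\beta$, and (\ref{length}) gives $d_F(y) \leq ca\beta\alpha' \leq D$. This is the second half of (\ref{twoclaims}).
\end{proof}

\section{Rigidity for rational curves}
\label{filtsection}

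We now construct the two filtrations to which the results of \S\ref{spansection} will be applied. The rational functions of bounded height do not form a field, so we let $q$ tend to infinity along an ultrafilter. Ultraproducts of Frobenius maps are familiar from the work of Hrushovski \cite{hrushovski}, but we need nothing beyond their definition.

Let $k$ be an algebraically closed field of characteristic $p$. The perfect closure $k(t^{1/p^\infty})$ of $k(t)$ is the union of the fields $k(t^\lambda)$ for $\lambda \in p^{\Z}$. We call the elements of $k[t^{1/p^\infty}]$ {\em polynomials}, and we measure their degrees in $t$. We will repeatedly use the following observation:
\begin{equation}
\label{basis}
\mbox{the $t^j$ with $j \in \Z[1/p]$ and $0 \leq j < \lambda$ form a basis of $k[t^{1/p^\infty}]$ over $k[t^\lambda]$.}
\end{equation}

For $f \in k(t^\lambda)$, let $\hgt(f)$ be $\lambda$ times the number of poles of $f$ on the projective line with coordinate $t^\lambda$, counted with multiplicity. This is independent of $\lambda$. It is the least number $h$ such that $f$ is a ratio of polynomials of degree $\leq h$. The height of a sum, product, or quotient is at most the sum of the heights, and $\hgt(f^p) = p\hgt(f)$. Comparing pole orders at each place shows that the height of a root of a monic equation is at most the sum of the heights of the coefficients.

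Now let $I$ be an infinite set of powers $q > 1$ of $p$, and fix a nonprincipal ultrafilter on $I$. ``Almost all $q$'' refers to this ultrafilter. Suppose given an algebraically closed field $k_q$ of characteristic $p$ for each $q \in I$. Let $\kappa \subset K$ be the ultraproducts of the fields $k_q \subset k_q(t^{1/p^\infty})$, and let $\sigma$ be the automorphism $(f_q) \mapsto (f_q^{\,q})$ of $K$. For a sequence $\lambda = (\lambda_q)$ in $p^{\Z}$, define
\begin{align*}
\calL_\lambda &:= \{(f_q) \in K \mid \mbox{for some $n \geq 0$, $f_q \in k_q(t^{\lambda_q/p^n})$ for almost all $q$}\}, \\
\calH_\lambda &:= \{(f_q) \in K \mid \mbox{for some $n \geq 0$, $\hgt(f_q) \leq p^n\lambda_q$ for almost all $q$}\}.
\end{align*}
These are perfect subfields of $K$ containing $\kappa$. Any two sequences are comparable for almost all $q$, so the $\calL_\lambda$ are totally ordered by inclusion, as are the $\calH_\lambda$. Writing $q\lambda$ for the sequence $(q\lambda_q)$, we have
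\begin{equation}
\label{shift}
\sigma(\calL_\lambda) = \calL_{q\lambda}, \qquad \sigma(\calH_\lambda) = \calH_{q\lambda}.
\end{equation}

\begin{lemma}
\label{regular}
The fields $\calL_\lambda$ and $\calH_\lambda$ are algebraically closed in $K$.
\end{lemma}

\begin{proof}
For $\calH_\lambda$ this follows from the bound on the height of a root. Suppose that $f \in K$ is algebraic over the perfect field $\calL_\lambda$. Then $f$ is a root of a separable equation over $\calL_\lambda$. So for some $n$ and almost all $q$, the element $f_q$ is separable over $k_q(t^{\lambda_q/p^n})$. It is also purely inseparable over this field, hence lies in it.
\end{proof}

The next lemma is where we use that our curves are rational.

\begin{lemma}
\label{disjoint}
For all $\lambda$ and $\mu$, the fields $\calL_\lambda$ and $\calH_\mu$ are linearly disjoint over their intersection.
\end{lemma}

\begin{proof}
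Let $f_1, \dots, f_e \in \calH_\mu$ be linearly dependent over $\calL_\lambda$. We must find a relation with coefficients in $\calL_\lambda \cap \calH_\mu$. There is an $n$ such that, for almost all $q$, the $q$th components of the $f_i$ have height $\leq p^n\mu_q$ and are dependent over $k_q(t^\nu)$, where $\nu := \lambda_q/p^n$.

Fix such a $q$. Multiplying by a common denominator turns these components into polynomials $g_1, \dots, g_e$ of degree $\leq ep^n\mu_q$, with the same linear relations. By (\ref{basis}), we may write $g_i = \sum_{0 \leq j < \nu} t^jg_{ij}$, where the $g_{ij} \in k_q[t^\nu]$ again have degree $\leq ep^n\mu_q$. The relations among the $g_i$ over $k_q(t^\nu)$ are the solutions of the system
\[
\sum_i \gamma_ig_{ij} = 0 \quad \mbox{for all } j.
\]
This system has a nonzero solution. By Cramer's rule, it has one in which the $\gamma_i \in k_q[t^\nu]$ have degree $\leq e^2p^n\mu_q$. As $q$ varies, these solutions define the required relation.
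\end{proof}

\begin{lemma}
\label{thresholds}
For each $q \in I$, let $x_q \in k_q[t]^N$ be a vector with $d_{k_q}(x_q) > B$. Put $x := (x_q) \in K^N$ and $y := \sigma(x)$. For every integer $1 \leq j \leq B$, there are sequences $\lambda$ and $\mu$ such that
\[
d_{\calL_\lambda}(y) \leq j < d_{\calL_\lambda}(x) \qquad \mbox{and} \qquad d_{\calH_\mu}(x) \leq j < d_{\calH_\mu}(y).
\]
\end{lemma}

\begin{proof}
For fixed $q$, the number $d_{k_q(t^\nu)}(x_q)$ is a nondecreasing function of $\nu \in p^{\Z}$. It equals $1$ for $\nu \leq 1$. By (\ref{basis}), it equals $d_{k_q}(x_q) > j$ when $\nu$ exceeds the degree of $x_q$. Let $\nu_q$ be the largest $\nu$ for which it is $\leq j$. Then $d_{\calL_\nu}(x) \leq j$. For each $n$ we have $q/p^n \geq p$ for almost all $q$, so $\calL_{q\nu}$ is contained in the ultraproduct of the fields $k_q(t^{p\nu_q})$. Hence $d_{\calL_{q\nu}}(x) > j$. By (\ref{shift}), $d_{\calL_{q\nu}}(y) = d_{\calL_\nu}(x)$, so we may take $\lambda := q\nu$.

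For the second assertion, call $x_q$ {\em $\nu$-dependent} if any $j+1$ of its coordinates satisfy a nontrivial linear relation whose coefficients are polynomials of degree $\leq \nu$. This holds when $\nu$ is at least the degree of $x_q$, because $j + 1 \geq 2$. It fails for $\nu < 1$. Indeed, by (\ref{basis}) with $\lambda = 1$, a relation of degree $< 1$ yields a nontrivial relation over $k_q$, whereas some $j+1$ coordinates are independent over $k_q$.

Let $\mu_q \in p^{\Z}$ be minimal such that $x_q$ is $\mu_q$-dependent. Then $d_{\calH_\mu}(x) \leq j$. Suppose that $d_{\calH_{\mu/q}}(x) \leq j$ as well. Clearing denominators, we find an $n$ such that $x_q$ is $(p^n\mu_q/q)$-dependent for almost all $q$. This contradicts minimality as soon as $q > p^n$. Therefore $d_{\calH_\mu}(y) = d_{\calH_{\mu/q}}(x) > j$.
\end{proof}

We can now prove the rigidity theorem, in the following precise form.

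\begin{theorem}[Theorem \ref{rigidity}]
\label{rigiditybody}
Let $c$, $B$, $m$, and $N$ be as in $(\ref{constants})$ and the line following it, and fix $p$. There is a $q_0$ with the following property. Let $q \geq q_0$ be a power of $p$, let $k$ be an algebraically closed field of characteristic $p$, and let $A$ be a $k$-point of the open set in Lemma $\ref{expopen}$. Then every unirational subvariety of $X_{A,q}$ lies in a linear subspace of $\P^{N-1}$ of dimension $< B$.
\end{theorem}

\begin{proof}
Suppose that a unirational subvariety lies in no such subspace. Choose $B+1$ points in the domain of a parametrization whose images are linearly independent, and pass a polynomial curve through them. This produces a vector $x \in k[t]^N$ with $A(x, x^{(q)}) = 0$ and $d_k(x) > B$.

So if the theorem is false, there is an infinite set $I$ of powers of $p$, and for each $q \in I$ a field $k_q$, a point $A_q$ of the open set in Lemma \ref{expopen}, and a vector $x_q \in k_q[t]^N$, such that
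\[
A_q(x_q, x_q^{(q)}) = 0 \qquad \mbox{and} \qquad d_{k_q}(x_q) > B.
\]
Form $\kappa$, $K$, $x$, and $y$ as above. The map $A := (A_q)$ is a $\kappa$-point of the same open set, so it is expanding, and $A(x,y) = 0$.

Let $\Omega$ be an algebraic closure of $K$, and use a bar to denote algebraic closure inside $\Omega$. If $E$ is one of the fields $\calL_\lambda$ or $\calH_\mu$, then $E$ is perfect and algebraically closed in $K$ by Lemma \ref{regular}. So $K$ and $\overline{E}$ are linearly disjoint over $E$, and $d_{\overline{E}} = d_E$ on vectors over $K$.

By Lemma \ref{thresholds}, Proposition \ref{jumpsexist} applies to $(x,y)$ and the fields $\overline{\calL}_\lambda$. It also applies, with $A$ transposed, to $(y,x)$ and the fields $\overline{\calH}_\mu$. Hence some $\overline{\calL}_\lambda$ is a jump for $(x,y)$, and some $\overline{\calH}_\mu$ is a jump for $(y,x)$. Let $F$ be the algebraic closure of $\calL_\lambda \cap \calH_\mu$. By Lemma \ref{disjoint}, the fields $\overline{\calL}_\lambda$ and $\overline{\calH}_\mu$ are algebraically independent over $F$, hence linearly disjoint over $F$. This contradicts Proposition \ref{notwojumps}.
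\end{proof}

\section{Rational connectedness}
\label{connsection}

In this section we prove Theorem \ref{rpoints} by writing down the curves. Fix $r \geq 2$, $c \geq 4r^2 - 1$, $m \geq 1$, $N = cm$, and $q$, and put
\[
\langle u, v \rangle := A(u, v^{(q)}) \in k^m.
\]
This pairing is linear in $u$ and $q$-linear in $v$. The differential of $v \mapsto \langle v, v \rangle$ at $v$ is $u \mapsto \langle u, v \rangle$.

\begin{lemma}
\label{smooth}
For general $A$, the following hold over every algebraically closed extension of $k$.
\begin{itemize}
\item[(i)] $X_{A,q}$ is a smooth connected complete intersection of dimension $N - m - 1$.
\item[(ii)] For every nonzero linear form $\ell$ on $k^m$, the bilinear form $\ell \circ A$ has corank $\leq m$.
\end{itemize}
\end{lemma}

\begin{proof}
The Jacobian criterion fails at $[v] \in X_{A,q}$ exactly when the linear map $A(\cdot, v^{(q)})$ has image in $\ker \ell$ for some $\ell \neq 0$. For fixed $[v]$ and $[\ell]$, requiring this map to kill $v$ and to have image in $\ker \ell$ imposes $N + m - 1$ independent linear conditions on $A$. The pairs $([v], [\ell])$ form a projective variety of dimension $N + m - 2$, so the bad $A$ form a proper closed subset. Complete intersections of positive dimension are connected, whence (i). For (ii), the square matrices of corank $> m$ have codimension $(m+1)^2$, while $[\ell]$ varies in $\P^{m-1}$.
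\end{proof}

\begin{lemma}
\label{surjective}
Suppose that $A$ satisfies Lemma $\ref{smooth}$(ii). If $V \subset k^N$ is a subspace of codimension at most $2(r^2-1)m$, then the map $\phi\colon V \rightarrow k^m$, $v \mapsto \langle v, v \rangle$, is surjective.
\end{lemma}

\begin{proof}
The fiber $\phi^{-1}(0)$ is nonempty, so it has dimension at least
\[
N - 2(r^2-1)m - m \geq 2r^2m.
\]
If $\phi$ is not smooth at $v$, then $\ell \circ A(\cdot, v^{(q)})$ vanishes on $V$ for some $[\ell] \in \P^{m-1}$. For fixed $\ell$, this confines $v^{(q)}$ to a subspace of dimension at most $2(r^2-1)m + m$. So the locus where $\phi$ is not smooth has dimension at most $2r^2m - 1$. Hence $\phi$ is smooth at some point of $\phi^{-1}(0)$, and its image contains a Zariski neighborhood of $0$. Since $\phi(av) = a^{q+1}\phi(v)$, the image is stable under scaling, so it is all of $k^m$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{rpoints}$]
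Let $A$ be as in Lemma \ref{smooth}. We may enlarge $k$, and so assume that the given points are distinct $k$-points $[v_{11}], \dots, [v_{rr}]$ of $X_{A,q}$. Call $u$ and $v$ {\em orthogonal} if $\langle u, v \rangle = \langle v, u \rangle = 0$. Because $k$ is perfect, the vectors orthogonal to a given one form a subspace of codimension at most $2m$.

By Lemma \ref{surjective}, we may choose vectors $v_{ij}$ for $i \neq j$ one at a time, each orthogonal to $v_{11}, \dots, v_{rr}$ and to those chosen before it, such that
\[
\langle v_{ij}, v_{ij} \rangle = -\langle v_{ii}, v_{jj} \rangle.
\]
Put $x(z_1, \dots, z_r) := \sum_{i,j} z_iz_j^q\,v_{ij}$. Since $\langle v_{ii}, v_{ii} \rangle = 0$, we get
\[
\langle x, x \rangle = \sum_{i \neq j} (z_iz_j^q)^{q+1}\bigl(\langle v_{ij}, v_{ij} \rangle + \langle v_{ii}, v_{jj} \rangle\bigr) = 0.
\]
The value of $x$ at the $i$th standard basis vector is $v_{ii}$. Restricting $x$ to a polynomial curve through the $r$ basis vectors gives a rational curve in $X_{A,q}$ through the given points.
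\end{proof}

For $r = 2$ the curve has the shape $(1, t, t^q, t^{q+1})$, which is known from the geometry of Hermitian surfaces \cite{ojiro}.

\section{Twisted surfaces}
\label{twistsection}

It remains to prove Theorems \ref{descent} and \ref{chains}. Writing $x \cdot y := \sum x_iy_i$, consider the $\F_p$-scheme
\[
Z := \{x \cdot y^{(q)} = y \cdot x^{(q)} = 0\} \subset \P^2 \times \P^2.
\]
The differentials of the two equations are $y^{(q)} \cdot dx$ and $x^{(q)} \cdot dy$, so $Z$ is a smooth surface. As a complete intersection of ample divisors, it is geometrically connected, with ${\rm{H}}^1(Z, \calO_Z) = 0$ and $\omega_Z = \calO(q-2, q-2)$. For $q = 2$ it is the supersingular K3 surface studied by Dolgachev and Kond\=o \cite{dolgachevkondo}. It is unirational over $\F_p$, by means of the map
\[
\P^2 \dashrightarrow Z, \qquad z \mapsto (z^{(q)},\, z \times z^{(q^2)}),
\]
where $\times$ is the cross product.

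Given a separable quadratic extension $L/K$ in characteristic $p$, let $Z'$ be the twist of $Z_K$ by $L/K$ and the involution $(x,y) \mapsto (y,x)$. It is a smooth projective $K$-surface with $Z'_L \simeq Z_L$. For any field $K'/K$, we have
\begin{equation}
\label{points}
Z'(K') = \{x \in \P^2(L \otimes_K K') \mid x \cdot \overline{x}^{(q)} = 0\},
\end{equation}
where the bar now denotes conjugation. The conic $x \cdot x = 0$ has an $\F_p$-point, so $Z'(K) \neq \emptyset$.

Both theorems come from the following inequality, an argument with tangent lines in the style of St\"ohr and Voloch \cite{stohrvoloch}. The degree of a map from a curve to $\P^2$ means the degree of the pullback of $\calO(1)$.

\begin{lemma}
\label{gauss}
Let $C$ be a smooth projective connected curve of genus $g$ over an algebraically closed field of characteristic $p$. Let $x, y\colon C \rightarrow \P^2$ be morphisms with $x \cdot y^{(q)} = 0$. If the differential of $x$ is not identically zero, then
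\[
q\deg y \leq 2\deg x + 2g - 2.
\]
\end{lemma}

\begin{proof}
Differentiating gives $dx \cdot y^{(q)} = 0$. The cross product $x \times dx$ is a nonzero triple of sections of $x^*\calO(2) \otimes \Omega^1_C$, and it is proportional to $y^{(q)}$, whose coordinates have no common zero. The ratio is therefore a nonzero section of $x^*\calO(2) \otimes \Omega^1_C \otimes y^*\calO(-q)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{descent}$]
Take $Z'$ as above, with $q = p$. It suffices to show that $Z'(K(t)) = Z'(K)$, since the same statement for the quadratic extensions $L(t_1, \dots, t_i)/K(t_1, \dots, t_i)$ then gives the general case by induction.

By (\ref{points}), a nonconstant $K(t)$-point is a nonconstant $L$-morphism $x\colon \P^1 \rightarrow \P^2$ with $x \cdot \overline{x}^{(q)} = 0$. Choose one of minimal degree $h > 0$. If its differential vanished, we could write $x(t) = x_1(t^p)$, and $x_1$ would be a solution of smaller degree. So Lemma \ref{gauss} applies. Since $\overline{x}$ also has degree $h$, it yields $qh \leq 2h - 2$, which is absurd.
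\end{proof}

\begin{proof}[Proof of Theorem $\ref{chains}$]
Let $k$ be algebraically closed of characteristic $p$, and take $q \geq 4$. Let $L/K$ be the extension of function fields given by the quotient map $E \rightarrow E/\{\pm 1\} = \P^1$, for an elliptic curve $E$ over $k$. Every projective $k$-threefold has a projective resolution of singularities which is an isomorphism over its smooth locus \cite{cossartpiltant}. So there is a smooth projective threefold $W$ with a morphism $W \rightarrow \P^1$ whose generic fiber is $Z'$. The arguments below apply over any algebraically closed extension of $k$.

Over a dense open $U \subset \P^1$, the fibers of $W$ are isomorphic to $Z_k$. This surface is the image of a smooth projective rational surface, so any two of its points are joined by a chain of rational curves. A point of $Z'(K)$ gives a section, which meets every fiber. Thus any two points above $U$ are joined by a chain, and $W$ is rationally chain connected.

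Let $\Delta \subset W$ be the closure of the curve $\{x = y\} \subset Z'$. We claim that every rational curve in $W$ lies in a fiber or in $\Delta$. This implies that $W$ is not rationally connected.

A rational curve which is not in a fiber gives an inclusion $K \subset K' := k(t)$ and a point of $Z'(K')$. By L\"uroth's theorem, $L$ does not embed in $K'$ over $k$, so $L' := L \otimes_K K'$ is a field. Let $C$ be the corresponding curve, of genus $g$. By (\ref{points}), our point is a morphism $x\colon C \rightarrow \P^2$ with $x \cdot \overline{x}^{(q)} = 0$, and we must show that $x = \overline{x}$.

Suppose not, and choose such an $x \neq \overline{x}$ of minimal degree $h$. It is nonconstant, since conjugation fixes $k$. If its differential vanished, then the ratios of its coordinates would be $p$th powers in $L'$, and extracting roots would give an example of smaller degree. So Lemma \ref{gauss} gives $qh \leq 2h + 2g - 2$.

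On the other hand, some ratio $f$ of coordinates of $x$ is not fixed by conjugation. Then $L' = k(t, f)$, with $[L' : k(t)] = 2$ and $[L' : k(f)] \leq h$. Riemann's inequality \cite[Cor.\,3.11.4]{stichtenoth} states that
\[
g \leq ([L' : k(t)] - 1)([L' : k(f)] - 1),
\]
so $g \leq h - 1$. We conclude that $qh \leq 4h - 4$, contrary to our choice of $q \geq 4$.
\end{proof}

\end{document}
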